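\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\scD}{\mathscr{D}}
\newcommand{\scT}{\mathscr{T}}
\newcommand{\scS}{\mathscr{S}}
\newcommand{\hb}{\widehat{\beta}}
\newcommand{\hS}{\widehat{S}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\crd}{crd}
\DeclareMathOperator{\wid}{wid}
\DeclareMathOperator{\Next}{Next}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{The Traveling Salesman Theorem for Surfaces in Hilbert Space}
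\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Schul's theorem estimates the length of the shortest curve through a subset of Hilbert space by a sum of squared beta numbers. Bishop and Krandel showed that for a Jordan arc this sum is comparable to length minus chord. We prove both theorems for surfaces of every dimension $d$. Connectedness is replaced by a scale-invariant lower bound on Urysohn width, which every continuum satisfies when $d=1$. We characterize the compact subsets of Hilbert space that lie on such a surface of finite area, and we estimate the least area. When the surface is a disk with flat boundary, we show that its beta sum is comparable to its area minus the area of the flat region with the same boundary. For $d\ge2$, results of the first kind were known in $\R^n$ with constants depending on $n$. The second result appears to be new even in $\R^3$.
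\end{abstract}

\tableofcontents

\section{Introduction}

Which subsets of Hilbert space lie on a $d$-dimensional surface of finite area, and how much area is needed? For $d=1$ this is the Analyst's Traveling Salesman Problem. It was solved by Jones in the plane \cite{Jo90}, by Okikiolu in $\R^n$ \cite{Ok92}, and by Schul in Hilbert space \cite{Sc07}; see \cite{BM,Kr21} for corrections to the last proof. Bishop \cite{Bi22} then found what Jones' sum measures on a Jordan arc in $\R^n$, namely the amount by which the arc is longer than its chord. Krandel \cite{Kr21} proved the same in Hilbert space.

Less is known for $d\ge2$. Azzam and Schul \cite{AS18} compared a beta sum of a lower regular set in $\R^n$ with its measure plus an error term, which counts the balls where the set is not bilaterally flat. Villa \cite{Vi20} removed the error term under a topological condition due to David \cite{Da04}, and Hyde \cite{Hy20} characterized arbitrary subsets of such surfaces. All of these results have constants depending on $n$. In Hilbert space, Hyde \cite{Hy21} obtained the Azzam--Schul theorem with its error term.

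We have two aims. The first is a $d$-dimensional traveling salesman theorem in Hilbert space, for arbitrary compact sets and with no error term. The second is the $d$-dimensional form of the Bishop--Krandel theorem. Our proofs use none of the traveling salesman theorems above.

\subsection{Overview}

Fix $d\ge1$. A \emph{plane} is an affine subspace of dimension $d$. Compact sets are separable, so we work in $\ell_2$. Fix $A\ge2000$ and an exponent $1\le p\le\infty$ with
\begin{equation}\label{e:p}
 d-2-2d/p<0 .
\end{equation}
Thus $p=2$ is always allowed, and $p=\infty$ is allowed when $d=1$.

\begin{defn}[Beta numbers]
For $s\ge0$ let $\sC_s(F)=\inf\sum_i\omega_d2^{-d}(\diam F_i+s)^d$, where the infimum is over countable covers of $F$ and $\omega_d$ is the volume of the unit $d$-ball. So $\sC_0=\sH^d_\infty$ is Hausdorff content. For a ball $B$ of radius $r$ and a plane $L$, put $E_t=\{y\in E\cap B:\dist(y,L)>tr\}$, and define
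\[
 \beta_E(B)^p=\inf_L\frac1{r^d}\int_0^1\sC_0(E_t)\,t^{p-1}dt,\qquad
 \hb_E(B)^p=\inf_L\frac1{r^d}\int_0^1\sC_{tr}(E_t)\,t^{p-1}dt .
\]
For $p=\infty$, both are Jones' number $\inf_L\sup_{E\cap B}\dist(\cdot,L)/r$.
\end{defn}

The number $\beta$ is that of \cite{AS18}. It ignores null sets, so it cannot detect whether an arbitrary set lies on a surface. The larger number $\hb$ charges a point at distance $t$ from $L$ as if it were a disk of radius $t$. Restricting the covers for this purpose is Hyde's idea \cite{Hy20}, although his restriction is different.

\begin{defn}[Multiresolution sums]
Let $E\subseteq\ell_2$ be compact with more than one point, and let $n_0$ be the largest integer with $2^{-n_0}>\diam E$. Choose any nested sequence $X_{n_0}\subseteq X_{n_0+1}\subseteq\cdots$ in which $X_n$ is a maximal $2^{-n}$-separated subset of $E$. Put
\[
 S(E)=\sum_{n\ge n_0}\sum_{x\in X_n}\beta_E\big(B(x,A2^{-n})\big)^2\,2^{-nd},
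\]
and define $\hS(E)$ in the same way using $\hb_E$.
\end{defn}

\begin{thm}[\cite{Sc07}, \cite{Kr21}]\label{t:old}
Let $d=1$ and $p=\infty$. The least length of a continuum containing $E$ is comparable to $\diam E+S(E)$. If $\Gamma$ is a Jordan arc with endpoints $a$ and $b$, then $S(\Gamma)\simeq\sH^1(\Gamma)-|a-b|$.
\end{thm}

Our substitute for connectedness says that a set has topological dimension at least $d$, uniformly over locations and scales.

\begin{defn}[Thick sets]
The \emph{Urysohn width} $\wid(K)$ of a compact set $K$ is the infimum of $\sup_w\diam g^{-1}(w)$ over continuous maps $g$ from $K$ to finite polyhedra of dimension at most $d-1$. A compact set $\Sigma$ with more than one point is \emph{$\kappa$-thick} if
\[
 \wid(\Sigma\cap B(x,r))\ge\kappa r\qquad\text{for all }x\in\Sigma,\ 0<r\le\diam\Sigma .
\]
\end{defn}

For $d=1$ every continuum is $1$-thick. For any $d$, Lebesgue's covering theorem shows that bi-Lipschitz images, and more generally quasisymmetric images, of a $d$-ball or $d$-sphere are thick. Thick sets may branch and have free boundary. They need not be orientable, doubling or Ahlfors regular.

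Unless a subscript says otherwise, implicit constants depend only on $d,p,A$ and, where it appears, $\kappa$.

\begin{maintheorem}\label{t:A}
Let $E\subseteq\ell_2$ be compact.
\begin{enumerate}[label=(\roman*)]
\item Every $\kappa$-thick set $\Sigma\supseteq E$ satisfies $(\diam E)^d+\hS(E)\lesssim\sH^d(\Sigma)$.
\item If $\hS(E)<\infty$, then $E$ lies in a $\kappa_d$-thick continuum $\Sigma$ with $\sH^d(\Sigma)\lesssim(\diam E)^d+\hS(E)$. Here $\kappa_d>0$ depends only on $d$.
\item Every $\kappa$-thick set $\Sigma$ satisfies $\sH^d(\Sigma)\simeq(\diam\Sigma)^d+S(\Sigma)$.
\end{enumerate}
\end{maintheorem}

\begin{defn}[Jordan disks and chords]
A \emph{Jordan disk} is the image $\Sigma=\gamma(\mathbb B)$ of the closed unit ball of $\R^d$ under a continuous injection. It has \emph{flat boundary} if $\gamma(\partial\mathbb B)$ lies in a plane $P$. Its \emph{chord} $D$ is then the union of $\gamma(\partial\mathbb B)$ and the bounded component of $P\setminus\gamma(\partial\mathbb B)$. We put $\crd(\Sigma)=\sH^d(D)$.
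\end{defn}

\begin{maintheorem}\label{t:B}
If $\Sigma\subseteq\ell_2$ is a $\kappa$-thick Jordan disk with flat boundary, then
\[
 S(\Sigma)\simeq\hS(\Sigma)\simeq\sH^d(\Sigma)-\crd(\Sigma).
\]
\end{maintheorem}

No regularity of the boundary and no smallness is assumed. For $d=1$ every Jordan arc is thick and has flat boundary, so these theorems contain Theorem \ref{t:old} for our range of $A$.

\begin{remark}[Thickness cannot be dropped]
Let $d=2$, and let $F\subseteq\R^3$ be the eight-corner Cantor set of dimension $2$. Growing very thin branching fingers out of a flat disk gives a Jordan disk of finite area that contains $F$. Every small scale contributes a definite amount to its beta sum, so the sum diverges.
\end{remark}

\begin{remark}[The main idea]
The difficulty is to count the balls in which $\Sigma$ is not flat. In $\R^n$ this is done in \cite{Vi20} with Federer--Fleming projections and the uniform rectifiability of quasiminimal sets \cite{DS00}, and both depend on $n$. We use one monotone quantity instead: the least value of the premeasure $\sH^d_t$ on images of $\Sigma$ under maps that move points by at most $t$. Where this quantity does not drop as $t$ increases, no deformation helps, so the set looks minimal and has density ratios at least $1$. No coarser cover helps either, so the density ratios are at most $1$. Equality in the monotonicity formula then forces a plane.
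\end{remark}

\subsection{Related Results and Questions}

Several steps adapt known ideas. The use of deformations to exploit topology comes from \cite{Da04,Vi20}. The limit argument in Section \ref{s:nonflat} resembles the direct approach to Plateau's problem in \cite{DDG16}. David and Le Donne \cite{DL20} used Bate's theorem to derive rectifiability from topological dimension, as we do in Lemma \ref{l:thick}. Our stopping times and patching of planes follow David and Semmes \cite{DS91}. The measure $\mu$ in Section \ref{s:excess} is the analogue of the one in \cite{Kr21}, and we use it as in the Lipschitz approximation of minimal surfaces.

We use the Hilbert structure through the monotonicity formula and Kirszbraun's theorem. We do not know the right analogue of Theorem \ref{t:B} in uniformly convex spaces (compare \cite{BM}). Nor do we know it for a boundary that is not flat, where the chord should presumably become a surface of least area.

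\subsection{Preliminaries}

Balls are closed, and $[F]_t$ is the closed $t$-neighborhood of $F$. For a plane $P$, we write $\pi=\pi_P$ for the orthogonal projection, $\pi^\perp y=y-\pi y$ for the \emph{height} of $y$, and $\Delta(z,r)=P\cap B(z,r)$. On a plane, $\sH^d_\infty$ and $\sH^d$ both equal Lebesgue outer measure $|\cdot|$. The part of a unit ball within $t\le1$ of a $(d-1)$-dimensional affine subspace or unit sphere has content $\lesssim_dt$.

Both beta numbers are $\lesssim1$. Up to constants they increase with $E$, and when $B$ is replaced by a larger ball of comparable radius. Up to constants they also increase with $p$: split the integral at a point $t_0$, use $\sC_{tr}(E_t)\lesssim r^d$ below $t_0$, and optimize.

\subsubsection{Results used}

\begin{thm}[\cite{LLNR22}; see also \cite{Pa20}]\label{t:width}
Every compact metric space satisfies $\wid(K)^d\lesssim_d\sH^d_\infty(K)$.
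\end{thm}

\begin{thm}[\cite{Ba20}]\label{t:bate}
Let $X$ be a complete metric space. Let $F\subseteq X$ be purely $d$-unrectifiable, with finite $\sH^d$ measure and positive lower density almost everywhere. Then the maps $f$ with $\sH^d(f(F))=0$ are uniformly dense among bounded $1$-Lipschitz maps $X\to\R^m$.
\end{thm}

\begin{thm}[\cite{Do85}]\label{t:dor}
Assume \eqref{e:p}. If $f:\R^d\to\R$ is Lipschitz with compact support, then
\[
 \int_{\R^d}\int_0^\infty\inf_{g\text{ affine}}\|f-g\|_{L^p(B(z,r))}^2\,r^{-3-2d/p}\,dr\,dz\lesssim\int|\nabla f|^2 .
\]
\end{thm}

Rectifiable subsets of $\ell_2$ of locally finite measure satisfy the area formula, and have density one and approximate tangent planes almost everywhere \cite{Ki94,AK00}. We also use the density theorems, Eilenberg's coarea inequality and Kirszbraun's theorem \cite[\S2.10]{Fe69}, together with basic degree theory.

\subsubsection{Thick sets}

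The next l emma also holds, with the same proof, for unbounded thick sets whose intersections with balls are compact.

\begin{lem}\label{l:thick}
Let $\Sigma$ be $\kappa$-thick. There is $c_1=c_1(d,\kappa)>0$ such that
\begin{equation}\label{e:robust}
 \sH^d_\infty\big(\varphi(\Sigma\cap B(x,r))\big)\ge c_1r^d
\end{equation}
whenever $x\in\Sigma$, $r\le\diam\Sigma$, and $\varphi$ is continuous and moves points by at most $\kappa r/4$. If $\Sigma$ has locally finite measure, then it is rectifiable, and almost every $y\in\Sigma$ has a tangent plane $T_y\ni y$, meaning that $\Sigma\cap B(y,s)\subseteq[T_y]_{o(s)}$ as $s\to0$.
\end{lem}

\begin{proof}
The image in \eqref{e:robust} has width at least $\kappa r/2$, so Theorem \ref{t:width} applies.

Split $\Sigma$ into a rectifiable part $\Sigma_r$ and a purely unrectifiable part $\Sigma_u$. At almost every $y\in\Sigma_u$ we have $\sH^d(\Sigma_r\cap B(y,s))=o(s^d)$, so $\Sigma_u$ has positive lower density there by \eqref{e:robust}. Suppose there is such a point $y$, and take $s$ small with $\sH^d(\Sigma\cap\partial B(y,s))=0$. On the compact set $X=\Sigma\cap B(y,s)$, the identity is a uniform limit of finite rank orthogonal projections. Theorem \ref{t:bate} therefore gives a $1$-Lipschitz map within $\kappa s/4$ of the identity that sends $\Sigma_u\cap X$ to a null set. The image of $X$ has measure $o(s^d)$, contrary to \eqref{e:robust}. Hence $\Sigma_u$ is null.

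A point of $\Sigma\cap B(y,s)$ at distance $2\sigma s$ from a plane brings measure $c_1(\sigma s)^d$ at distance at least $\sigma s$ from that plane. So approximate tangent planes are tangent planes.
\end{proof}

\subsubsection{Cubes and horizontal trees}

Let $E$ be compact. By scaling we assume $\frac12\le\diam E<1$. There are nested finite Borel partitions $\scD_k$ of $E$, for $k\ge0$, whose members $Q$ are indexed by centers $x_Q\in X_{5k}$ and satisfy
\[
 E\cap\tfrac14B_Q\subseteq Q\subseteq2B_Q,\qquad B_Q=B(x_Q,r_Q),\quad r_Q=32^{-k}.
\]
This is Christ's construction \cite{Ch90}, and it needs no doubling. Give each point of $X_{5k+5}$ a nearest point of $X_{5k}$ as its parent. The closure of the set of descendants of $x_Q$ lies in $\frac{32}{31}B_Q$, and it stays at distance at least $(\frac12-\frac1{31})r_Q$ from the other centers of that generation. Now make these closed sets disjoint from the top down.

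We regard each cube as carrying its generation, and write $\scD$ for the set of all cubes. If $E$ is thick, then \eqref{e:robust} gives
\begin{equation}\label{e:cube}
 \sH^d(Q)\ge\sH^d_\infty(Q)\gtrsim r_Q^d .
\end{equation}

A \emph{tree} with root $R$ is a family of subcubes of $R$ that contains, along with any $Q$, all cubes from $Q$ up to $R$. Given $\Lambda\ge100$ and a plane $P$, call $Q$ \emph{horizontal} if $\diam\pi^\perp(E\cap\Lambda B_Q)\le r_Q/2$.

\begin{lem}\label{l:cone}
Let $\scT$ be a tree of horizontal cubes with root $R$. Then
\begin{equation}\label{e:cone}
 |\pi^\perp y-\pi^\perp x_Q|\le\tfrac12\max(r_Q,|y-x_Q|)\qquad(y\in E\cap\Lambda B_R,\ Q\in\scT).
\end{equation}
The centers of cubes in $\scT$ satisfy $|\pi x_Q-\pi x_{Q'}|\ge\frac12|x_Q-x_{Q'}|$ and lie on the graph of a $1$-Lipschitz map $P\to P^\perp$.
\end{lem}

\begin{proof}
Let $Q^*\supseteq Q$ be the smallest cube with $y\in\Lambda B_{Q^*}$. The left side of \eqref{e:cone} is at most $r_{Q^*}/2$. If $Q^*\ne Q$, then $|y-x_Q|\ge(\Lambda-2)r_{Q^*}/32\ge r_{Q^*}$. This proves \eqref{e:cone}. The nets are nested, so distinct centers satisfy $|x_Q-x_{Q'}|\ge\min(r_Q,r_{Q'})$. Their heights therefore differ by at most half their distance. Apply Kirszbraun's theorem.
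\end{proof}

\subsection{Constants}

In Sections \ref{s:nonflat}--\ref{s:excess}, $\Sigma$ is $\kappa$-thick, $\sH^d(\Sigma)<\infty$, $\frac12\le\diam\Sigma<1$, and $\scD$ is its system of cubes. We put $\Lambda=300A$. We then fix $\epsilon$ by Lemma \ref{l:tilt}, and finally $N$ by Lemma \ref{l:rigid}. Section \ref{s:suff} has its own constants.

\section{Non-flat cubes}\label{s:nonflat}

Call $Q$ \emph{flat} if some plane $L\ni x_Q$ satisfies
\[
 \Sigma\cap2\Lambda B_Q\subseteq[L]_{\epsilon r_Q}\quad\text{and}\quad\pi_L(\Sigma\cap2\Lambda B_Q)\supseteq L\cap\Lambda B_Q .
\]
For an open set $U$, let $\scD(U)=\{Q:3B_Q\subseteq U\}$. This family contains all subcubes of its members. We prove the following packing estimate.

\begin{prop}\label{p:nonflat}
For every $\epsilon>0$ and every open set $U$,
\[
 \sum_{Q\in\scD(U)\text{ not flat}}r_Q^d\le C(\epsilon,d,A,\kappa)\,\sH^d(\Sigma\cap U).
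\]
\end{prop}

\subsection{Relaxed area and tight cubes}

Fix a compact set $K\subseteq\Sigma$ of positive measure, and define
\[
 m(t)=\inf\big\{\sH^d_t(\varphi(K)):\varphi:K\to\ell_2\text{ continuous},\ |\varphi(y)-y|\le t\big\}.
\]
Here $\sH^d_t$ uses covers by sets of diameter at most $t$. The function $m$ is nonincreasing, and $0\le m\le\sH^d(K)$.

Let $N\ge\max(24,16/\kappa)$. For a generation $k$, put $r=32^{-k}$ and $h=r/N$. Choose $\varphi$ admissible for $m(h)$, a cover of $\varphi(K)$ by subsets $F_i$ of diameter at most $h$, and points $p_i\in F_i$, so that the measure
\[
 \nu=\sum_i\omega_d(\diam F_i/2)^d\,\delta_{p_i}
\]
has total mass $\|\nu\|\le m(h)+2^{-k}\sH^d(K)$. Then
\begin{equation}\label{e:nu}
 \nu(B(y,t+2h))\ge\sH^d_\infty\big(\varphi(K\cap B(y,t))\big).
\end{equation}
By \eqref{e:robust}, the right side is at least $c_1t^d$ if $y\in\Sigma$, $\Sigma\cap B(y,t)\subseteq K$ and $4h/\kappa\le t\le\diam\Sigma$.

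\begin{defn}
A cube $Q\in\scD_k$ is \emph{interior} if $\Sigma\cap NB_Q\subseteq K$ and $Nr\le\frac12$. An interior cube is \emph{tight} if
\begin{equation}\label{e:tight}
 \nu(B(z,s-2h))\le\sH^d_\infty\big([\psi(\Sigma\cap B)]_h\big)+r^d/N
\end{equation}
for every ball $B=B(z,s)\subseteq NB_Q$ with $s>2h$ and every continuous $\psi:\Sigma\cap B\to2B$ that fixes $\Sigma\cap\partial B$ pointwise. The other interior cubes are \emph{slack}.
\end{defn}

\begin{lem}\label{l:slack}
The sum of $r_Q^d$ over the slack cubes of all generations is at most $C(N,d,\kappa)\sH^d(K)$.
\end{lem}

\begin{proof}
Let $\scS$ be the set of slack cubes in $\scD_k$, and let $\scS'\subseteq\scS$ be maximal with $3Nr$-separated centers. We build two competitors for $m(8Nr)$.

For each $Q\in\scS'$, take $B$ and $\psi$ violating \eqref{e:tight}. These balls are disjoint. On each $K\cap B$, replace $\varphi(y)$ by $\varphi(y)+\psi(y)-y$. The new map is continuous, moves points by at most $4Nr$, and sends $K\cap B$ into $[\psi(\Sigma\cap B)]_h$, a set of diameter at most $5Nr$. The sets $F_i$ with $p_i\in B(z,s-2h)$ do not meet $\varphi(K\setminus B)$. Discard them, and cover $[\psi(\Sigma\cap B)]_h$ afresh. This gives
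\[
 m(8Nr)\le\|\nu\|-\#\scS'\,r^d/N .
\]

Alternatively, keep $\varphi$, discard each $F_i$ with $p_i\in\frac13B_Q$ for some $Q\in\scS$, and add the balls $4NB_Q$ with $Q\in\scS'$ to the cover. The balls $\frac13B_Q$ are disjoint, and by \eqref{e:nu} each has $\nu$-measure at least $c_1(r/4)^d$. This gives
\[
 m(8Nr)\le\|\nu\|-\#\scS\,c_1(r/4)^d+\#\scS'\,\omega_d(4Nr)^d .
\]

Combining the two inequalities,
\[
 \#\scS\,r^d\le C(N,d,\kappa)\big(m(r/N)-m(8Nr)+2^{-k}\sH^d(K)\big).
\]
As $k$ varies, the intervals $[r/N,8Nr]$ have overlap $O(\log N)$. Since $m$ is monotone, summing over $k$ proves the lemma.
\end{proof}

\subsection{Tight cubes are flat}

\begin{lem}\label{l:rigid}
If $N$ is large enough in terms of $\epsilon,\Lambda,d,\kappa$, then every tight cube is flat.
\end{lem}

\begin{proof}
Suppose there are counterexamples with $N_j\to\infty$. Translate and dilate each so that $x_Q=0$ and $r=1$. We obtain sets $\Sigma_j$, maps $\varphi_j$ and measures $\nu_j$, with $h_j=1/N_j$ and $\diam\Sigma_j\ge N_j$.

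\emph{Step 1: a limit.} Taking $\psi$ to be the identity in \eqref{e:tight} gives
\[
 \nu_j(B(z,s-2h_j))\le\omega_d(s+h_j)^d+h_j .
\]
With \eqref{e:nu}, this bounds the number of $1/R$-separated points of $\Sigma_j\cap B(0,R)$ by some $n(R)$, for all large $j$. For $R=1,2,\ldots$ in turn, list $n(R)$ points of $\Sigma_j\cap B(0,R)$, allowing repetition, that are $1/R$-dense in it when $j$ is large. Call the whole list $x^j_1,x^j_2,\ldots$. After applying a unitary map, we may assume that $x_n^j$ lies in the span of $e_1,\ldots,e_n$ for $n\le j$. Along a subsequence, $x_n^j\to x_n$ for every $n$.

Let $Y$ be the closure of $\{x_n\}$. Its points are limits of points of $\Sigma_j$, and $0\in Y$. For each ball $B$, the set $Y\cap B$ is compact and $\Sigma_j\cap B\subseteq[Y\cap B]_{o(1)}$. Move the atoms of $\nu_j$ to nearest points of $Y$ and take a weak limit. We obtain a Radon measure $\nu$ on $Y$ such that, for $B=B(z,s)$ and $s_j\to s$,
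\[
 \nu(\operatorname{int}B)\le\liminf\nu_j(B(z,s_j))\le\limsup\nu_j(B(z,s_j))\le\nu(B).
\]
Consequently
\begin{equation}\label{e:reg}
 c_1s^d\le\nu(B(y,s))\le\omega_ds^d\qquad(y\in Y,\ s>0),
\end{equation}
and $\nu$ is comparable to $\sH^d|_Y$.

The set $Y$ is $\kappa$-thick. Indeed, a map from $Y\cap B(y,s)$ to a finite $(d-1)$-polyhedron extends to a neighborhood. Take $y_j\in\Sigma_j$ tending to $y$. The extension identifies two points of $\Sigma_j\cap B(y_j,s)$ at distance at least $\kappa s-o(1)$, and these pairs have a limit pair in $Y\cap B(y,s)$. So Lemma \ref{l:thick} applies to $Y$.

\emph{Step 2: no holes.} Let $y\in Y$ and $B=B(y,s)$. Suppose that $Y\cap B\subseteq[L]_{\sigma s}$ for a plane $L\ni y$, where $\sigma>0$ is small in terms of $d$ and $c_1$. Let $g_j:\Sigma_j\cap B\to L$ be continuous with $\sup|g_j-\pi_L|\to0$. We claim that for large $j$ the image of $g_j$ contains the open disk $\Delta\subseteq L$ of center $y$ and radius $(1-3\sigma)s$.

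Suppose instead that $g_j$ omits some $w_j\in\Delta$ for infinitely many $j$. Let $\tau_j$ push $\Delta\setminus\{w_j\}$ radially from $w_j$ onto $\partial\Delta$, and fix $L\setminus\Delta$. Let $\chi:B\to[0,1]$ be continuous, equal to $1$ on $(1-\sigma)B$ and to $0$ on $\partial B$. Put
\[
 \psi_j(u)=\chi(u)\,\tau_j(g_j(u))+(1-\chi(u))\,u .
\]
For large $j$ we have $|g_j(u)-u|\le2\sigma s$, so $g_j(u)\notin\Delta$ whenever $\chi(u)<1$. It follows that the image of $\psi_j$ lies within $5\sigma s$ of the sphere $L\cap\partial B$. Then \eqref{e:tight} gives $\nu(\operatorname{int}B)\lesssim_d\sigma s^d$, contrary to \eqref{e:reg}.

\emph{Step 3: $\nu=\sH^d|_Y$.} Let $y$ have a tangent plane $L$. Step 2 applies for any small $\sigma$ once $s$ is small. Taking $g_j=\pi_L\circ\varphi_j$ and using \eqref{e:nu}, we get $\nu(B(y,s))\ge\omega_d(1-3\sigma)^ds^d$. With \eqref{e:reg}, this shows that $\nu$ has density one at $y$. The rectifiable set $Y$ also has density one almost everywhere. Differentiation of doubling measures gives $\nu=\sH^d|_Y$.

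\emph{Step 4: $Y$ lies in a plane.} Fix $y\in Y$ with a tangent plane, and a smooth compactly supported function $\xi$ on $\R$. For small $|a|$, let
\[
 \psi(z)=z+a\,\xi(|z-y|^2)(z-y).
\]
Take a large ball $B$ centered at $y$ with $\nu(\partial B)=0$. The content of a compact set is the limit of the contents of its neighborhoods. So \eqref{e:tight} passes to the limit and gives $\nu(B)\le\sH^d(\psi(Y\cap B))$. By Step 3 and the area formula, the first variation in $a$ vanishes:
\[
 \int\Big(d\cdot\xi(|z-y|^2)+2\xi'(|z-y|^2)\big(|z-y|^2-\dist(y,T_z)^2\big)\Big)\,d\nu(z)=0 .
\]
By \eqref{e:reg}, this identity extends to $\xi(u)=e^{-u/t}$. It then says that
\[
 G(t)=t^{-d/2}\int e^{-|z-y|^2/t}\,d\nu(z)
\]
has derivative
\[
 G'(t)=t^{-2-d/2}\int\dist(y,T_z)^2\,e^{-|z-y|^2/t}\,d\nu(z)\ge0 .
\]
The upper bound in \eqref{e:reg} gives $G\le\int_{\R^d}e^{-|u|^2}du$. Density one at $y$ shows that $G(0+)$ equals this bound. Hence $G'=0$, so $y\in T_z$ for almost every $z$. Applying this to a countable dense set of points $y$, we find one plane $L=T_z$ containing $Y$.

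Now $\Sigma_j\cap B(0,2\Lambda)\subseteq[L]_{o(1)}$. By Step 2 with $g_j=\pi_L$, the projection of this set covers $L\cap B(0,\Lambda)$ for large $j$. So the cubes were flat, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:nonflat}]
Take finitely many maximal cubes $M_i$ of $\scD(U)$, and let $K=\Sigma\cap\bigcup3B_{M_i}\subseteq U$. The cubes $Q\subseteq M_i$ with $r_Q\le r_{M_i}/2N$ are interior. By Lemmas \ref{l:slack} and \ref{l:rigid}, the non-flat ones contribute at most $C\sH^d(K)$. The remaining subcubes of each $M_i$ form $O(\log N)$ generations, each contributing $\lesssim\sH^d(M_i)$ by \eqref{e:cube}. The $M_i$ are disjoint, and the finite family was arbitrary.
\end{proof}

\section{Horizontal trees: Theorem \ref{t:A}(i)}\label{s:trees}

We now pass from the packing estimate to the sum of squares.

\begin{prop}\label{p:upper}
For every open set $U$,
\[
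 \sum_{Q\in\scD(U)}\hb_\Sigma(\Lambda B_Q)^2\,r_Q^d\lesssim\sH^d(\Sigma\cap U).
\]
\end{prop}

\subsection{Sums near a Lipschitz graph}

\begin{lem}\label{l:graph}
Let $f:P\to P^\perp$ and $\varrho:P\to[0,\infty)$ be $10$-Lipschitz with compact support. Let $\scT$ be a family of cubes such that, for each $Q\in\scT$,
\[
 \varrho(\pi x_Q)\le3r_Q,\qquad|\pi^\perp y-f(\pi y)|\le\varrho(\pi y)\quad\text{for }y\in\Sigma\cap\Lambda B_Q .
\]
Suppose also that within each generation the points $\pi x_Q$ are $r_Q/2$-separated. Then
\[
 \sum_{Q\in\scT}\hb_\Sigma(\Lambda B_Q)^2\,r_Q^d\lesssim\int|\nabla f|^2+|\{\varrho>0\}| .
\]
\end{lem}

\begin{proof}
We may assume $p\ge2$. Let $\Delta_Q=\Delta(\pi x_Q,2\Lambda r_Q)$, and let $g_Q$ be the best affine approximation to $f$ in $L^2(\Delta_Q)$. Its slope is $\lesssim1$. So $F=|f-g_Q|+\varrho$ has Lipschitz constant $\lesssim1$, and $F\lesssim r_Q$ on $\Delta_Q$. The distance from $y\in\Sigma\cap\Lambda B_Q$ to the graph $L$ of $g_Q$ is at most $F(\pi y)$.

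If this distance exceeds $t$, then for a small constant $c$ the disk $\Delta(\pi y,cF(\pi y))$ lies in $\Delta_Q\cap\{F>t/2\}$. The part of $\Sigma\cap\Lambda B_Q$ above five times this disk has diameter $\lesssim F(\pi y)$, since $\varrho\le F$. Vitali's covering lemma gives
\[
 \sC_t\big(\{y\in\Sigma\cap\Lambda B_Q:\dist(y,L)>t\}\big)\lesssim|\Delta_Q\cap\{F>t/2\}| .
\]
Integrating in $t$, or arguing directly if $p=\infty$, we obtain
\[
 \hb_\Sigma(\Lambda B_Q)^2r_Q^d\lesssim r_Q^{d-2-2d/p}\big(\|f-g_Q\|_{L^p(\Delta_Q)}^2+\|\varrho\|_{L^p(\Delta_Q)}^2\big).
\]

Since $p\ge2$, the first squared norm is at most the sum of the squared norms of its coordinates. The $L^2$ projection onto affine functions is bounded on $L^p$. So Theorem \ref{t:dor} and the separation of the centers bound the sum of the first terms by $C\int|\nabla f|^2$.

For the second terms, cover $\{\varrho>0\}$ by disks $\Delta(z_i,\varrho_i/20)$ with disjoint fifths, where $\varrho_i=\varrho(z_i)$. Then $\sum\varrho_i^d\lesssim|\{\varrho>0\}|$. Since $p\ge2$, we have $\|\varrho\|^2_{L^p(\Delta_Q)}\lesssim\sum\varrho_i^{2+2d/p}$, summed over the disks that meet $\Delta_Q$. Such disks have $\varrho_i\lesssim r_Q$, and each occurs for boundedly many $Q$ in a generation. By \eqref{e:p}, the $i$th disk contributes $\lesssim\varrho_i^d$ in total.
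\end{proof}

\begin{lem}\label{l:tree}
A tree $\scT$ of horizontal cubes with root $R$ satisfies
\[
 \sum_{Q\in\scT}\hb_\Sigma(\Lambda B_Q)^2r_Q^d\lesssim r_R^d .
\]
\end{lem}

\begin{proof}
Translate $P$ so that it contains $x_R$. Let $f$ be the Lipschitz map of Lemma \ref{l:cone}, and put $\varrho(z)=2\inf_{Q\in\scT}(r_Q+|z-\pi x_Q|)$. By \eqref{e:cone}, $|\pi^\perp y-f(\pi y)|\le\varrho(\pi y)$ on $\Sigma\cap\Lambda B_R$, and $\Lambda B_R$ contains every $\Lambda B_Q$. Multiply $f$ and $\varrho$ by a radial cutoff that equals $1$ on $\Delta(x_R,\Lambda r_R)$ and falls linearly to $0$ at twice the radius. Now apply Lemma \ref{l:graph}.
\end{proof}

\subsection{Counting the trees}

Define the \emph{shadow} of a cube by $a(Q)=\sup_P|\pi_PQ|\le\sH^d(Q)$.

\begin{lem}\label{l:tilt}
There are $\epsilon,c_2>0$, depending only on $d$ and $\Lambda$, with the following property. If $Q$ is flat but not horizontal with respect to $P$, then $|\pi_PQ|\le a(Q)-c_2r_Q^d$.
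\end{lem}

\begin{proof}
Scale so that $r_Q=1$, and let $L$ be the plane from the definition of flatness. Since $Q$ is not horizontal, two points of $L$ at distance at most $2\Lambda$ have heights differing by at least $\frac14$. So the Jacobian of $\pi_P|_L$ satisfies $J\le1-1/(128\Lambda^2)$.

Tile $L$ by cubes of side $\sqrt\epsilon$, and let $W$ be the union of the tiles that meet $\pi_LQ$. Projecting the $\epsilon$-neighborhood of each tile gives
\[
 |\pi_PQ|\le(J+C_d\sqrt\epsilon)\,|W| .
\]
Put $h=2\sqrt{d\epsilon}$. By the second flatness condition, $W\setminus\pi_LQ$ lies in the set $F$ of points of $L$ within $h$ of both $Q$ and $\Sigma\setminus Q$. Given $z\in F$ and $t=32^{-i}\in[32h,1]$, there is a subcube $Q'\subseteq Q$ of scale $t$ within $h$ of $z$. The disk in $L$ of center $\pi_Lx_{Q'}$ and radius $t/8$ lies in $B(z,3t)$ and misses $F$, because $\Sigma\cap\frac14B_{Q'}\subseteq Q$. Thus $F$ is uniformly porous down to scale $32h$, and $|F|\le C_dh^\alpha$ for some $\alpha=\alpha(d)>0$.

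Finally, $\pi_LQ$ contains a disk of radius $\frac18$. So for small $\epsilon$,
\[
 |\pi_PQ|\le(J+C_d\sqrt\epsilon)(|\pi_LQ|+C_dh^\alpha)\le|\pi_LQ|-c_2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:upper}]
Fix a maximal cube $M\in\scD(U)$, and let $\mathcal N$ be the sum of $r_Q^d$ over its non-flat subcubes. Declare $M$ a \emph{top}. Given a top $R$, choose $P_R$ with $|\pi_{P_R}R|\ge a(R)-\frac12c_2r_R^d$. Let $\Next(R)$ consist of the maximal proper subcubes of $R$ that are not horizontal with respect to $P_R$, and declare these tops as well.

Put $e(Q)=\sH^d(Q)-a(Q)\ge0$. The measure of a projection is subadditive and at most $\sH^d$. With Lemma \ref{l:tilt}, this gives
\begin{align*}
 e(R)+\tfrac12c_2r_R^d&\ge\sum_{Q\in\Next(R)}\big(\sH^d(Q)-|\pi_{P_R}Q|\big)\\
 &\ge\sum_{Q\in\Next(R)}e(Q)+c_2\sum_{Q\in\Next(R)\text{ flat}}r_Q^d .
\end{align*}
Let $t_n$ be the sum of $r_R^d$ over the tops produced at step $n$. It is finite by \eqref{e:cube}. Summing the last inequality, the terms $e$ telescope, and
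\[
 c_2(t_1+\dots+t_{n+1})\le e(M)+\tfrac12c_2(t_0+\dots+t_n)+c_2\mathcal N .
\]
Hence $\sum t_n\lesssim\sH^d(M)+\mathcal N$.

A cube with a flat child has at most $C_d$ children, because their centers are separated and close to a plane. So the sum of $r_Q^d$ over all children of tops is also $\lesssim\sH^d(M)+\mathcal N$. Every subcube of $M$ is either a top or lies in a horizontal tree rooted at a child of a top. By Lemma \ref{l:tree}, the subcubes of $M$ contribute $\lesssim\sH^d(M)+\mathcal N$ to the beta sum. Now sum over $M$ and use Proposition \ref{p:nonflat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}(i)]
Let $E\subseteq\Sigma$. To a point $x$ of the $n$th net of $E$, assign the cube $Q\ni x$ of $\Sigma$ with $2^{-n-8}<r_Q\le2^{-n-3}$. Each cube is assigned at most five times, and $B(x,A2^{-n})\subseteq\Lambda B_Q$. Thus
\begin{equation}\label{e:transfer}
 \hS(E)\lesssim\sum_{Q\in\scD}\hb_\Sigma(\Lambda B_Q)^2r_Q^d .
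\end{equation}
Apply Proposition \ref{p:upper} with $U=\ell_2$. The bound on $(\diam E)^d$ follows from \eqref{e:robust}.
\end{proof}

\section{Excess area: the upper bound in Theorem \ref{t:B}}\label{s:excess}

This half of Theorem \ref{t:B} needs only a spanning condition. Let $D$ be a nonempty compact subset of a plane $P$, with relative boundary $\partial D\subseteq\Sigma$. Then $\Sigma^*=\Sigma\cup(P\setminus D)$ is closed. Say that $\Sigma$ \emph{spans} $D$ if every continuous map $g:\Sigma^*\to P$ that equals $\pi$ outside a bounded set is onto.

A Jordan disk with flat boundary spans its chord. Indeed, suppose that $g$ omits $w$, and let $O$ be the interior of $D$. Extend $g|_{P\setminus O}$ to a map $\tilde g:P\to P$. Then $\deg(\tilde g,O,w)=1$. The embedded sphere $\gamma|_{\partial\mathbb B}$ has winding number $\pm1$ about $O$. By the product formula, $\tilde g\circ\pi\circ\gamma$ has degree $\pm1$ at $w$. It agrees with $g\circ\gamma$ on $\partial\mathbb B$, so $g\circ\gamma$ takes the value $w$, a contradiction.

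\begin{prop}\label{p:excess}
If $\Sigma$ spans $D$, then $\hS(\Sigma)\lesssim\sH^d(\Sigma)-|D|$.
\end{prop}

Define a measure on $P$ by setting $\mu(F)=\sH^d(\Sigma^*\cap\pi^{-1}F)-|F|$ for bounded Borel sets $F$. Since $\pi\Sigma^*=P$, it is nonnegative. It has compact support, and $\mu(P)\le\sH^d(\Sigma)-|D|$.

\begin{lem}[Height bound]\label{l:height}
There is $\eta=\eta(d,\kappa)>0$ with the following property. If $\mu(\Delta(z,2r))\le\eta r^d$, then the heights of any two points of $\Sigma^*$ above $\Delta(z,r)$ differ by at most $r/10$.
\end{lem}

\begin{proof}
Scale so that $r=1$, and write $\Delta=\Delta(z,1)$. We may assume that $\diam\Sigma>\frac1{10}$, since otherwise the claim is trivial. Let $V=\Sigma^*\cap\pi^{-1}(2\Delta)$. Let $J$ be the tangential Jacobian of $\pi$ on $\Sigma^*$, and let $n(w)\ge1$ be the number of points above $w$. By Lemma \ref{l:thick} and the area formula,
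\[
 \int_V(1-J)\,d\sH^d+\int_{2\Delta}(n-1)=\mu(2\Delta)\le\eta .
\]
Let $\tau$ be the pointwise Lipschitz constant of $\pi^\perp|_{\Sigma^*}$. The set $\Sigma^*$ has tangent planes almost everywhere, since $T_y=P$ at almost every $y\in\Sigma\cap P$. At points with a tangent plane, $\tau^2\le1-J^2\le2(1-J)$. Hence $\tau'=\tau+\sqrt\eta$ satisfies $\int_V\tau'\lesssim\sqrt\eta$. The set $G=\{w\in2\Delta:n(w)=1\}$ has $|2\Delta\setminus G|\le\eta$. Let $u(w)$ be the height of the point above $w\in G$.

Take distinct $w,w'\in G$, with points $y,y'$ above them. We claim that $y$ and $y'$ lie in one component of the compact slice $\Sigma^*\cap\pi^{-1}[w,w']$. Otherwise the slice splits into disjoint compact sets $K\ni y$ and $K'\ni y'$. On the part of $\Sigma^*$ above the line through $w$ and $w'$, define a real function $v$ by requiring $\pi+v\,(w'-w)$ to equal $w$ on $K$, $w'$ on $K'$, and $\pi$ elsewhere. It is continuous because $n(w)=n(w')=1$. Extend $v$ continuously to $\Sigma^*$ with bounded support. Then $\pi+v\,(w'-w)$ omits the midpoint of $[w,w']$, contrary to spanning.

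A continuum of finite length contains a rectifiable arc between any two of its points. So $|u(w)-u(w')|$ is at most the integral of $\tau'\,d\mathcal H^1$ over the slice. Apply Eilenberg's inequality to the slices above the lines parallel to a vector $b\ne0$. It gives
\[
 \int_{G\cap(G-b)}|u(w+b)-u(w)|\,dw\lesssim\int_V\tau'\,d\sH^d\lesssim\sqrt\eta .
\]
Integrating over $|b|\le4$, we find $u_0$ with $\int_G|u-u_0|\lesssim\sqrt\eta$. Therefore $V'=\{y\in V:|\pi^\perp y-u_0|>\frac1{40}\}$ satisfies
\[
 \sH^d(V')\le|\pi V'|+\eta\lesssim\sqrt\eta .
\]

Every $y\in\Sigma^*$ has $\sH^d(\Sigma^*\cap B(y,\frac1{40}))\gtrsim1$. If $\dist(y,\Sigma)\le\frac1{80}$, this follows from \eqref{e:robust}. Otherwise $P\setminus D$ contains the disk of radius $\frac1{80}$ about $y$. If $y$ lies above $\Delta$ and $|\pi^\perp y-u_0|>\frac1{20}$, then $\Sigma^*\cap B(y,\frac1{40})\subseteq V'$. This is impossible for small $\eta$.
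\end{proof}

\begin{proof}[Proof of Proposition \ref{p:excess}]
Let $\Omega$ be the union, over all $r>0$, of the open disks of radius $3r$ with $\mu$-measure greater than $\eta r^d$. It is bounded, and $|\Omega|\lesssim\mu(P)$ by Vitali's lemma. Lemma \ref{l:height} applies to every $z\notin\Omega$ and every $r$. Thus the part of $\Sigma^*$ above $P\setminus\Omega$ is the graph of a $\frac1{10}$-Lipschitz map $f$, which vanishes outside a bounded set. Extend $f$ to $P$ by Kirszbraun's theorem, and put $\varrho=\dist(\cdot,P\setminus\Omega)$. Lemma \ref{l:height} gives $|\pi^\perp y-f(\pi y)|\le\varrho(\pi y)$ for all $y\in\Sigma$. The area formula on $P\setminus\Omega$ gives
\[
 \int|\nabla f|^2\lesssim\mu(P\setminus\Omega)+|\Omega|\lesssim\mu(P).
\]

Let $U=\pi^{-1}\Omega$. By Proposition \ref{p:upper}, the cubes of $\scD(U)$ contribute at most $C\sH^d(\Sigma\cap U)\le C(|\Omega|+\mu(P))$ to \eqref{e:transfer}.

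For any other cube $Q$, some $z\notin\Omega$ lies within $3r_Q$ of $\pi x_Q$. Suppose that another center of the same generation projected within $r_Q/2$ of $\pi x_Q$. Both centers would lie above $\Delta(z,4r_Q)$, so their distance would be at most $(\frac12+\frac25)r_Q<r_Q$, which is impossible. Hence Lemma \ref{l:graph} applies to $\scD\setminus\scD(U)$, and these cubes also contribute $\lesssim\mu(P)$.
\end{proof}

\section{The sufficient conditions}\label{s:suff}

It remains to bound area by the beta sums. Let $E$ be compact with $\frac12\le\diam E<1$, and build its cubes from the given nets. We may take $p=1$. We treat two cases together.
\begin{itemize}
\item \emph{Case I:} $E$ is $\kappa$-thick, and the coefficient is $\beta$.
\item \emph{Case II:} $E$ is arbitrary, and the coefficient is $\hb$.
\end{itemize}
For each $Q$, choose $b_Q$ larger than the coefficient of $AB_Q$, and a plane $L_Q$ for which the defining expression is less than $b_Q$. Put $\sB=\sum b_Q^2r_Q^d$. The $b_Q$ can be as close to the coefficients as we like. So we may assume that $\sB<\infty$ and prove our estimates with $\sB$ in place of the beta sum.

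Put $\delta=10^{-5}$. We use small constants $\lambda,\theta,\eta$, where $\eta$ is a power of $\frac1{32}$. They depend only on $d$, and also on $\kappa$ in Case I. The constant $\epsilon$ is chosen last.

\subsection{The stopping time}

Call $Q$ \emph{bad} if $b_Q>\epsilon$. Every other cube satisfies
\begin{equation}\label{e:sup}
 E\cap1000B_Q\subseteq[L_Q]_{\epsilon'r_Q},\qquad\epsilon'=C\epsilon^{1/(d+1)} .
\end{equation}
Indeed, a point of $E\cap1000B_Q$ at distance at least $tr_Q$ from $L_Q$, with $t\le1$, forces $b_Q\gtrsim t^{d+1}$. This follows from \eqref{e:robust} in Case I, and from the definition of $\sC_s$ in Case II.

A cube that is not bad is \emph{thin} if it lies within $\eta r_Q/4$ of a $(d-1)$-dimensional affine subspace, and \emph{good} otherwise. In Case I there are no thin cubes, by \eqref{e:cube}. A good cube $Q$ contains $d+1$ points, each at distance more than $\eta r_Q/4$ from the affine span of its predecessors. Therefore, for any plane $L$,
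\begin{equation}\label{e:angle}
 Q\subseteq[L]_{32\epsilon'r_Q}\quad\Longrightarrow\quad\angle(L,L_Q)\le C(d,\eta)\,\epsilon' .
\end{equation}

Declare the cube $Q_0=E$ a \emph{top}. For each top $R$ we define $\Next(R)$ as follows, and declare its members tops.
\begin{itemize}
\item If $R$ is bad, $\Next(R)$ is the set of its children.
\item If $R$ is thin, $\Next(R)$ is the set of its subcubes of scale $\eta r_R$.
\item If $R$ is good, put $P=L_R$. Call a good subcube $Q$ \emph{steep} unless $L_Q$ is a graph over $P$ of slope at most $\delta$. Let $\Next(R)$ consist of the maximal subcubes that are bad, thin or steep.
\end{itemize}
Let $Z_R$ be the part of $R$ not covered by $\Next(R)$. It is empty unless $R$ is good.

Fix a good top $R$. By \eqref{e:sup}, each subcube $Q$ that is not contained in a member of $\Next(R)$ has
\[
 \diam\pi^\perp(E\cap100B_Q)\le(200\delta+2\epsilon')r_Q\le r_Q/64 .
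\]
So these cubes and their children form a horizontal tree for $\Lambda=100$, and Lemma \ref{l:cone} applies to it. Centers of disjoint cubes are at distance at least $\frac14\max(r_Q,r_{Q'})$. Hence
\begin{equation}\label{e:disjoint}
 \text{the disks }\Delta(\pi x_Q,r_Q/20),\ Q\in\Next(R),\text{ are disjoint.}
\end{equation}
Letting $Q$ shrink to a point in \eqref{e:cone}, we also get
\begin{equation}\label{e:Z}
 |\pi^\perp y-\pi^\perp y'|\le\tfrac12|y-y'|\qquad(y\in Z_R,\ y'\in R).
\end{equation}
Let $\scT(R)$ be this tree with the bad and thin members of $\Next(R)$ removed. For $Q\in\scT(R)$, \eqref{e:angle} shows that $L_Q$ is the graph of an affine map $g_Q:P\to P^\perp$ of slope at most $2\delta$.

\begin{lem}\label{l:energy}
Let $R$ be a good top. Then
\[
 \sum_{Q\in\Next(R)\text{ steep}}r_Q^d+\big(\sH^d(Z_R)-|\pi Z_R|\big)\le C\sum_{Q\in\scT(R)}b_Q^2r_Q^d+C_d\theta^2r_R^d .
\]
In Case I the last term can be omitted.
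\end{lem}

\begin{proof}
Call $Q,Q'\in\scT(R)$ \emph{neighbors} if their generations differ by at most one and the disks $\Delta(\pi x_Q,4r_Q)$ and $\Delta(\pi x_{Q'},4r_{Q'})$ meet. By Lemma \ref{l:cone}, each cube has at most $C_d$ neighbors, and $4B_Q\subseteq1000B_{Q'}$ for each of them. Put $\Delta_Q=\Delta(\pi x_Q,r_Q)$ and
\[
 \alpha(Q,Q')=r_Q^{-1}\sup_{\Delta_Q}|g_Q-g_{Q'}|,\qquad\sigma_Q^2=r_Q^{-d-2}\int_{\Delta_Q}\dist(z,\pi R)^2\,dz .
\]
If $z\in\Delta_Q$, then $r_Q\ge\dist(z,\pi R)$. Summing a geometric series under the integral gives $\sum_{\scT(R)}\sigma_Q^2r_Q^d\le C_dr_R^d$.

\emph{Step 1: comparing planes.} By \eqref{e:sup} and \eqref{e:angle}, neighbors satisfy $\alpha(Q,Q')\le\epsilon'':=C(d,\eta)\epsilon'$. We claim that also
\begin{equation}\label{e:alpha}
 \alpha(Q,Q')\le C(b_Q+b_{Q'})+\theta\sigma_Q ,
\end{equation}
without the last term in Case I.

Scale so that $r_Q=1$, and suppose that $\alpha=\alpha(Q,Q')>0$. The points of $2\Delta_Q$ where $|g_Q-g_{Q'}|\le\lambda\alpha$ lie in a slab of width $8\lambda$. To see this, take a scalar component of $g_Q-g_{Q'}$ that attains $\alpha$ on $\Delta_Q$. If such points exist, its gradient has length at least $\alpha/4$. Let $E'$ consist of the points of $R$ that project into $2\Delta_Q$ outside this slab. Then $E'\subseteq4B_Q$ by \eqref{e:cone}, and each point of $E'$ is at distance more than $\lambda\alpha/4$ from $L_Q$ or from $L_{Q'}$. Integrating over the distances between $\lambda\alpha/8$ and $\lambda\alpha/4$ gives
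\[
 b_Q+b_{Q'}\gtrsim\lambda\alpha\,\sC_s(E'),
\]
where $s=0$ in Case I and $s=\lambda\alpha/8$ in Case II.

In Case I, $Q\setminus E'$ lies within $C(\lambda+\epsilon')$ of a $(d-1)$-dimensional affine subspace. So \eqref{e:cube} gives $\sC_0(E')\gtrsim1$, and \eqref{e:alpha} follows.

In Case II we take $\epsilon''\le\theta\lambda$. We may assume that $\alpha>\theta\sigma_Q$, and then $\sigma_Q<\lambda$. By Chebyshev's inequality, half of $\Delta_Q$ lies within $C_d\sigma_Q$ of $\pi R$. Removing the $C_d\lambda$-neighborhood of the slab, we see that a quarter of $\Delta_Q$ lies within $C_d\sigma_Q$ of $\pi E'$. So every finite cover $\{F_i\}$ of $E'$ has $\sum(\diam F_i+\sigma_Q)^d\gtrsim1$. Since $s>\lambda\theta\sigma_Q/8$, we get $\sC_s(E')\gtrsim(\lambda\theta)^d$, and \eqref{e:alpha} follows again.

\emph{Step 2: patching.} Let $\scT_k=\scT(R)\cap\scD_k$ and $V_k=\bigcup_{Q\in\scT_k}3\Delta_Q$. From the generation of $R$ onward, these sets decrease. Choose smooth functions $\chi_Q\ge0$ supported in $4\Delta_Q$, with $|\nabla^i\chi_Q|\le C_dr_Q^{-i}$ for $i\le2$ and $\sum_{\scT_k}\chi_Q=1$ on $V_k$. Define
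\[
 h_k=\sum_{Q\in\scT_{k+1}}\ \sum_{Q'\in\scT_k}\chi_Q\chi_{Q'}(g_Q-g_{Q'}),\qquad f=\sum_kh_k .
\]
Since $g_R=0$, induction gives $\sum_{j<k}h_j=\sum_{\scT_k}\chi_Qg_Q$ on $V_k$. Also $|h_k|\le C_d\epsilon''32^{-k}$. Hence
\begin{equation}\label{e:fg}
 |f-g_Q|\le C_d\epsilon''r_Q\quad\text{on }3\Delta_Q,\text{ for all }Q\in\scT(R).
\end{equation}
Let $s_k$ be the sum of $\alpha(Q,Q')^2r_Q^d$ over neighbors $Q\in\scT_{k+1}$, $Q'\in\scT_k$. Then $\|\nabla^ih_k\|_2^2\le C_d32^{2k(i-1)}s_k$ for $i\le2$. For $j\le k$, integration by parts gives
\[
 |\langle\nabla h_j,\nabla h_k\rangle|\le C_d\|\nabla^2h_j\|_2\|h_k\|_2\le C_d32^{j-k}\sqrt{s_js_k}.
\]
Thus $f\in W^{1,2}$, and by \eqref{e:alpha},
\[
 \int|\nabla f|^2\le C_d\sum_ks_k\le C\sum_{\scT(R)}b_Q^2r_Q^d+C_d\theta^2r_R^d ,
\]
without the last term in Case I.

\emph{Step 3: conclusion.} If $Q\in\Next(R)$ is steep, then $g_Q$ has slope greater than $\delta$. By \eqref{e:fg} and Poincar\'e's inequality, the integral of $|\nabla f|^2$ over $\frac1{20}\Delta_Q$ is at least $c_d\delta^2r_Q^d$. These disks are disjoint by \eqref{e:disjoint}, which bounds the sum over steep cubes.

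By \eqref{e:sup} and \eqref{e:fg}, $Z_R$ lies on the graph of $f$. By \eqref{e:Z}, $f$ is $1$-Lipschitz on $\pi Z_R$. Its approximate derivative there agrees almost everywhere with its weak derivative. So the area formula gives $\sH^d(Z_R)\le|\pi Z_R|+C_d\int|\nabla f|^2$.
\end{proof}

\begin{prop}\label{p:tops}
In both cases $\sum_{R\text{ top}}r_R^d\lesssim1+\sB$. In Case I,
\begin{equation}\label{e:shadow}
 \sH^d(E)\le|\pi Z_{Q_0}|+C\sB ,
\end{equation}
where $\pi$ is the projection onto $L_{Q_0}$.
\end{prop}

\begin{proof}
The bad cubes have $\sum r_Q^d\le\epsilon^{-2}\sB$. By \eqref{e:sup}, a cube has at most $C_d$ children unless they are all bad. So the children of bad tops also have $\sum r_Q^d\lesssim\sB$.

If $R$ is thin, the centers of $\Next(R)$ project to $\eta r_R/2$-separated points of a $(d-1)$-dimensional subspace. Hence $\sum_{\Next(R)}r_Q^d\le C_d\eta r_R^d$. If $R$ is good, then \eqref{e:disjoint} gives $\sum_{\Next(R)}r_Q^d\le C_dr_R^d$, and Lemma \ref{l:energy} controls the good members of $\Next(R)$. Each cube lies in at most two of the trees $\scT(R)$.

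Let $T_g$ and $T_t$ be the sums of $r_R^d$ over the good tops and the thin tops in the first $n$ generations. They are finite, and the preceding estimates give
\begin{align*}
 T_t&\le1+C\sB+C_dT_g+C_d\eta T_t,\\
 T_g&\le1+C\sB+C_d\theta^2T_g+C_d\eta T_t .
\end{align*}
For small $\eta$ and $\theta$ we get $T_g+T_t\lesssim1+\sB$, uniformly in $n$.

In Case I there are no thin cubes and no terms containing $\theta$. So the tops other than $Q_0$ have $\sum r_R^d\lesssim\sB$. In both cases, the points that lie in infinitely many tops form an $\sH^d$-null set, and every other point lies in some $Z_R$. Since $\sH^d(Z_R)\lesssim r_R^d$ by \eqref{e:Z}, we obtain \eqref{e:shadow} from Lemma \ref{l:energy}.
\end{proof}

\subsection{Theorem \ref{t:A}}

\begin{proof}[Proof of Theorem \ref{t:A}(ii) and (iii)]
Part (iii) follows from part (i), the inequality $\beta\le\hb$, and \eqref{e:shadow}.

For (ii) we use Case II. If $R$ is a good top, let $G_R$ be the Lipschitz graph of Lemma \ref{l:cone} over $\Delta(\pi x_R,2r_R)$. It contains $Z_R$ and the centers of all cubes in $\scT(R)\cup\Next(R)$. If $R$ is bad or thin, take for each $Q\in\Next(R)$ a flat $d$-disk of center $x_R$ and radius $2r_R$ that contains $x_Q$. Let $G_R$ be the union of these disks, and note that $r_R\le r_Q/\eta$ for each of them. Put
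\[
 \Sigma=E\cup\bigcup_{R\text{ top}}G_R .
\]
The sets $G_R$ cover almost all of $E$. So $\sH^d(\Sigma)\lesssim\sum_{R\text{ top}}r_R^d\lesssim1+\sB$. Each $G_R$ is compact and lies in $3B_R$, and there are finitely many of each scale. Hence $\Sigma$ is compact and $\diam\Sigma\le7$.

Let $x\in E$ and $r\le7$. Take the largest cube $Q\ni x$ with $r_Q\le\eta r/8$, and the smallest top $R\supseteq Q$. If $R$ is good, then $x_Q\in G_R$. Otherwise $r_R\le r/8$ and $x_R\in G_R$. In either case $G_R$ meets $B(x,r/4)$, and $r_R\ge r_Q\gtrsim_dr$. Since $G_R$ is a union of $1$-Lipschitz graphs over disks of radius $2r_R$, we get $\wid(\Sigma\cap B(x,r))\gtrsim_dr$. For $x\in G_R$ the same bound holds: use $G_R$ itself if $r\le6r_R$, and use $B(x_R,r/2)\subseteq B(x,r)$ otherwise. So $\Sigma$ is $\kappa_d$-thick.

Finally, each $G_R$ is connected and meets $G_Q$ for every $Q\in\Next(R)$. Their union is therefore connected. We have just seen that it is dense in $\Sigma$, so $\Sigma$ is a continuum.
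\end{proof}

\subsection{Theorem \ref{t:B}}

\begin{proof}[Proof of Theorem \ref{t:B}]
Let $\Sigma=\gamma(\mathbb B)$ have chord $D$. Proposition \ref{p:excess} gives $S(\Sigma)\le\hS(\Sigma)\lesssim\sH^d(\Sigma)-\crd(\Sigma)$.

For the converse, apply Case I to $E=\Sigma$. Write $Z=Z_{Q_0}$, and let $\pi$ be the projection onto $L_{Q_0}$. Since $|\pi D|\le\crd(\Sigma)$, by \eqref{e:shadow} it suffices to show that $W=\pi Z\setminus\pi D$ has measure zero.

Let $w\in W$. The map $\pi\circ\gamma$ has degree zero at $w$, because $w$ lies in an unbounded component of the complement of $\pi\gamma(\partial\mathbb B)$. Indeed, either $\pi$ is injective on the plane of $D$ and this follows from $w\notin\pi D$, or $\pi\gamma(\partial\mathbb B)$ lies in a hyperplane of $L_{Q_0}$. By \eqref{e:Z}, $w$ has exactly one preimage, and it is interior to $\mathbb B$. So $\pi\circ\gamma$ has degree zero at $w$ on every small ball about this preimage. By Hopf's theorem we can change the map inside such a ball, using only values close to $w$, so that it omits $w$. Thus any finite subset of $W$ is omitted by continuous maps $\Sigma\to L_{Q_0}$ arbitrarily close to $\pi$.

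Suppose that $|W|>0$, and take $y\in Z$ such that $\pi y$ is a density point of $W$. Let $Q\ni y$ be a small cube, put $r=r_Q$, and tile $L_{Q_0}$ by cubes of side $\lambda r$. If $r$ is small enough, every tile meeting $\Delta(\pi y,2r)$ has a point of $W$ in its interior. Perturb $\pi$ so that it omits one such point in each of these tiles, and then push radially onto the boundaries of the tiles. This gives a continuous map from $\Sigma\cap B(y,r)$ to a $(d-1)$-dimensional polyhedron that differs from $\pi$ by at most $C_d\lambda r$.

By \eqref{e:sup}, $\Sigma\cap B(y,r)$ lies within $\epsilon'r$ of a plane of slope at most $\delta$. So the fibers of this map have diameter at most $C_d(\lambda+\epsilon')r<\kappa r$. This contradicts thickness. Hence $|W|=0$, and $\sH^d(\Sigma)-\crd(\Sigma)\lesssim S(\Sigma)$.
\end{proof}

\begin{thebibliography}{LLNR22}
\bibitem[AK00]{AK00} L. Ambrosio and B. Kirchheim, Rectifiable sets in metric and Banach spaces, \emph{Math. Ann.} 318 (2000).
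\bibitem[AS18]{AS18} J. Azzam and R. Schul, An analyst's traveling salesman theorem for sets of dimension larger than one, \emph{Math. Ann.} 370 (2018).
\bibitem[Ba20]{Ba20} D. Bate, Purely unrectifiable metric spaces and perturbations of Lipschitz functions, \emph{Acta Math.} 224 (2020).
\bibitem[Bi22]{Bi22} C. J. Bishop, The traveling salesman theorem for Jordan curves, \emph{Adv. Math.} 404 (2022), 108443.
\bibitem[BM]{BM} M. Badger and S. McCurdy, Subsets of rectifiable curves in Banach spaces I, II, arXiv:2002.11878 and arXiv:2208.10288.
\bibitem[Ch90]{Ch90} M. Christ, A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral, \emph{Colloq. Math.} 60/61 (1990).
\bibitem[Da04]{Da04} G. David, Hausdorff dimension of uniformly non flat sets with topology, \emph{Publ. Mat.} 48 (2004).
\bibitem[DDG16]{DDG16} G. De Philippis, A. De Rosa and F. Ghiraldin, A direct approach to Plateau's problem in any codimension, \emph{Adv. Math.} 288 (2016).
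\bibitem[DL20]{DL20} G. C. David and E. Le Donne, A note on topological dimension, Hausdorff measure, and rectifiability, \emph{Proc. Amer. Math. Soc.} 148 (2020).
\bibitem[Do85]{Do85} J. R. Dorronsoro, A characterization of potential spaces, \emph{Proc. Amer. Math. Soc.} 95 (1985), 21--31.
\bibitem[DS91]{DS91} G. David and S. Semmes, Singular integrals and rectifiable sets in $\R^n$, \emph{Ast\'erisque} 193 (1991).
\bibitem[DS00]{DS00} G. David and S. Semmes, Uniform rectifiability and quasiminimizing sets of arbitrary codimension, \emph{Mem. Amer. Math. Soc.} 144 (2000).
\bibitem[Fe69]{Fe69} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem[Hy20]{Hy20} M. Hyde, A $d$-dimensional analyst's travelling salesman theorem for general sets in $\R^n$, arXiv:2006.16677.
\bibitem[Hy21]{Hy21} M. Hyde, A $d$-dimensional analyst's travelling salesman theorem for subsets of Hilbert space, arXiv preprint, 2021.
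\bibitem[Jo90]{Jo90} P. W. Jones, Rectifiable sets and the traveling salesman problem, \emph{Invent. Math.} 102 (1990).
\bibitem[Ki94]{Ki94} B. Kirchheim, Rectifiable metric spaces: local structure and regularity of the Hausdorff measure, \emph{Proc. Amer. Math. Soc.} 121 (1994).
\bibitem[Kr21]{Kr21} J. Krandel, The traveling salesman theorem for Jordan curves in Hilbert space, arXiv:2107.07017.
\bibitem[LLNR22]{LLNR22} Y. Liokumovich, B. Lishak, A. Nabutovsky and R. Rotman, Filling metric spaces, \emph{Duke Math. J.} 171 (2022).
\bibitem[Ok92]{Ok92} K. Okikiolu, Characterization of subsets of rectifiable curves in $\R^n$, \emph{J. London Math. Soc.} 46 (1992).
\bibitem[Pa20]{Pa20} P. Papasoglu, Uryson width and volume, \emph{Geom. Funct. Anal.} 30 (2020).
\bibitem[Sc07]{Sc07} R. Schul, Subsets of rectifiable curves in Hilbert space---the analyst's TSP, \emph{J. Anal. Math.} 103 (2007).
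\bibitem[Vi20]{Vi20} M. Villa, Higher dimensional Jordan curves, arXiv preprint.
\end{thebibliography}
\end{document}
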